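\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\pr}[1]{\textsc{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Submatrix Recovery and the Log-Density Threshold\\ from Noisy Linear Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Reductions from planted clique locate the computational barrier of submatrix detection for many pairs of distributions $(\mP,\mQ)$. Two other barriers have been out of their reach in sparse graphs. One is the barrier for recovering the submatrix, and the other is the log-density barrier for detecting a subgraph that is polynomially denser than its background. We derive both, at their conjectured exponents, from the hardness of one testing problem: sparse linear equations over a large field, of any fixed arity $r\ge4$, of which a $K^{-\sigma}$ fraction are correct. Here $K$ is the number of variables and $\sigma>0$ can be arbitrarily small.

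We show that a $k\times k$ submatrix with $k\ge\sqrt n$ is hard to recover when $\chi^2(\mP\|\mQ)\le n^{1-\epsilon}/k^2$, for all pairs whose likelihood ratio obeys a lower tail condition. This gives the planted dense subgraph recovery conjecture at every edge density up to $1/2$. The same reduction gives the dense versus random conjecture for $k=n^\beta$ with $\beta<1/2$, and hence $n^{1/4-\epsilon}$ hardness of densest $k$-subgraph on random instances. Our hypothesis is a large-field version of the conjectured trade-off between time and samples for noisy XOR. It is stronger than the usual constant-noise assumption, and we support it with a low-degree lower bound. We do not obtain these results from planted clique.
\end{abstract}

\section{Introduction}

In a submatrix problem, an $n\times n$ matrix of samples from $\mQ$ hides a $k\times k$ block of samples from $\mP$. Brennan, Bresler and Huleihel \cite{BBH19} showed that, under the planted clique conjecture, the barrier for \emph{detecting} the block is the same for a wide class of pairs $(\mP,\mQ)$. They left open two cases in which the barrier seems to lie elsewhere.

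The first is \emph{recovery}. For $k\gg\sqrt n$, a sum test detects the block once the divergence between $\mP$ and $\mQ$ exceeds $n^2/k^4$. Known efficient methods need divergence $n/k^2$ to find it. For graphs, the optimality of $n/k^2$ is the planted dense subgraph recovery conjecture \cite{CX16,HWX15}. It holds for low-degree polynomials \cite{SW22}, and Li \cite{Li26} derives recovery lower bounds from a low-degree conjecture. Reductions have given less. Brennan and Bresler \cite{BB20} reached $n/k^2$ in a semirandom model. Bresler and Jiang \cite{BJ23} reached $(n/k^2)^{3/2}$ in the standard model with constant edge density. Both start from partite planted clique. For the sparse case $p=cq=n^{-\Theta(1)}$ of \cite{HWX15}, we know of no reduction that passes the detection barrier.

The second is the \emph{log-density} regime, where $p$ and $q$ are different powers of $n$. The dense versus random conjecture, which goes back to \cite{BCCFV10}, places the barrier for $k\ll\sqrt n$ at $\log_kp=\log_nq$. The evidence for it consists of lower bounds against sum-of-squares \cite{JPRX23} and low-degree tests \cite{DMW25}.

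\begin{question}
Do the recovery barrier and the log-density barrier follow from the hardness of a single testing problem that is not about planted subgraphs?
\end{question}

We show that they do. The problem is sparse learning parity with noise over a large field, in the high-noise regime that Bresler and Harbuzova \cite{BH26} study for noisy XOR.

\subsection{Contributions to Techniques for Average-Case Reductions}

\begin{itemize}
\item \textbf{Growing lists of guesses.} We guess a few variables and propagate them through the equations, obtaining lists of guesses for other variables. One list becomes the index set of the matrix, and its right guesses become the planted set. Entries count the equations that the guesses satisfy. For recovery we guess $k^2n^{\epsilon-1}$ variables. A sum test on the output is then too weak to confirm a guess against all its competitors, while a recovery algorithm is strong enough. This is how a testing problem yields a gap between detection and recovery.
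\item \textbf{Multiscale Poisson kernels.} The lists give Poisson counts at every scale of likelihood ratio. We combine one count per dyadic scale into a sample from $\mP$ or $\mQ$, losing only logarithmic factors in $\chi^2$ divergence.
\end{itemize}

Several ingredients are borrowed. Guessing part of a solution and expanding through neighborhoods is an algorithmic idea from \cite{AKS98,BCCFV10}. Graphs on the labels of random linear constraints give the integrality gaps of \cite{BCGVZ12}. Our kernel plays the role of the rejection kernels of \cite{BBH18,BBH19}. Checking a recovered set on an independent copy of the data follows \cite{HWX15,BBH18}.

\subsection{Outline of the Paper}

Section \ref{sec:def} defines the problems and Section \ref{sec:sum} states the results. Sections \ref{sec:lists} and \ref{sec:kernel} develop the two techniques. Section \ref{sec:red} gives the reduction, and Section \ref{sec:bar} deduces the lower bounds. Section \ref{sec:ev} proves the low-degree bound for our hypothesis, and Section \ref{sec:open} lists open problems.

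\subsection{Notation}

We write $\Poi(\lambda)$ for the Poisson law, $\bF$ for the field of prime order $F$, and $(K)_r=K(K-1)\cdots(K-r+1)$. Limits are taken as $n\to\infty$, and inequalities are asserted for large $n$. Algorithms are randomized. As in \cite{BBH19}, they can evaluate explicit expressions and sample explicit laws exactly.

\section{Submatrix Problems and Noisy Linear Equations}\label{sec:def}

\subsection{Submatrix Recovery and Dense Subgraph Detection}

We call $(\mP,\mQ)$ \emph{computable} if one can sample from $\mQ$ and evaluate $f=d\mP/d\mQ$ in $\mathrm{poly}(n)$ time. The pair may depend on $n$.

\begin{definition}[Submatrix Recovery]
Let $S$ be a uniform $k$-subset of $[n]$. Given $S$, an $n\times n$ matrix has independent entries, with law $\mP$ on $S\times S$ and $\mQ$ elsewhere. An algorithm \emph{locates} $S$ if, for some constant $\eta>0$ and all large $n$, it outputs a $k$-set $\hat S$ such that $|\hat S\cap S|\ge\eta k$ with probability at least $\eta$.
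\end{definition}

For $\mP=\mathrm{Bern}(p)$ and $\mQ=\mathrm{Bern}(q)$, the entries above the diagonal form the planted dense subgraph model $\mathcal G(n,k,p,q)$. A test \emph{has advantage} if the limit superior of its Type I$+$II error is less than one.

\subsection{Sparse Linear Equations over a Large Field}

\begin{definition}[Noisy Linear Equations]
In $\pr{lin}_r(K,F,m,\pi)$, a secret $y\in\bF^K$ is uniform and we observe $\Poi(m)$ independent equations
$$c_1y_{w_1}+\dots+c_ry_{w_r}=h.$$
The tuple $(w_1,\dots,w_r)$ of distinct variables is uniform, and the $c_i$ are independent uniform nonzero elements of $\bF$. Under $H_0$, the right side $h$ is uniform. Under $H_1$, each equation is \emph{clean} with probability $\pi$, in which case $h$ is correct. Otherwise $h$ is uniform.
\end{definition}

Given $y$, each ordered tuple independently carries $\Poi(\mu)$ equations, where $\mu=m/(K)_r$. Throughout the paper we write
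\begin{equation}\label{eq:ab}
\ell=\lceil K/F\rceil,\qquad b=\mu K\ell^{r-2},\qquad a=\pi b .
\end{equation}

\section{Summary of Results}\label{sec:sum}

Our hypothesis has two parameters, an integer $r\ge4$ and a constant $\sigma>0$.

\begin{conjecture}[\pr{lin} Conjecture]\label{conj}
Let $K,F,m$ and $1/\pi$ be efficiently computable functions of $n$, each equal to $n^{c+o(1)}$ for its own constant $c>0$, with $\pi\ge K^{-\sigma}$. Suppose that for some constant $\epsilon>0$, either
\begin{enumerate}
\item[(i)] $F\le K$ and $m\pi^2\le K^{1-\epsilon}F^{r-2}$; or
\item[(ii)] $F\ge K$ and $\log_K(m\pi/K^{r-1})\le\log_F(1/\pi)-\epsilon$.
\end{enumerate}
Then no test for $\pr{lin}_r(K,F,m,\pi)$ running in time $K^{O(\ell)}$ has advantage.
\end{conjecture}

Part (i) is the trade-off $m\pi^2\approx K(KF/\ell)^{r/2-1}$ of the Kikuchi hierarchy \cite{WEM19} at level $\ell\approx K/F$. For constant $\pi$, Kocurek and Manohar \cite{KM25} obtain this trade-off for refutation, up to logarithms. The factor $\pi^2$ is the one conjectured for noisy XOR \cite{BH26}. Part (ii) concerns polynomial time, and it agrees with (i) at $F=K$.

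We have not seen the conjecture stated in this form. It goes beyond constant-noise assumptions in one important way. In our regime there are short linear dependencies among the clean equations, and the conjecture asserts that they are lost among dependencies that hold by accident. Proposition \ref{prop:ld} proves this for low-degree tests. The supports are uniformly random, so the conjecture differs from the one for arbitrary expanding supports that was refuted in \cite{Ref26}.

\begin{theorem}[Main Recovery Lower Bound]\label{thm:rec}
Assume part (i) of Conjecture \ref{conj} for some $r\ge4$ and some $\sigma>0$. Fix $\beta\in[1/2,1)$ and $\epsilon>0$, and let $k=\lfloor n^\beta\rfloor$. Suppose that $(\mP,\mQ)$ is computable and that
$$\chi^2(\mP\|\mQ)\le\frac{n^{1-\epsilon}}{k^2}\qquad\text{and}\qquad\mQ\left(f<1-n^{-\epsilon}\right)=o(n^{-2}).$$
Then no polynomial time algorithm locates the submatrix.
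\end{theorem}

The theorem places no other condition on the upper tail of $f$. In the class \pr{uc-c} of \cite{BBH19}, $\chi^2$ is at most a constant times the symmetric KL divergence. For pairs in that class that meet the lower tail condition, the theorem therefore covers the whole region marked open in their recovery diagram. Their three main examples, Gaussian biclustering and sparse and general planted dense subgraph, all qualify.

\begin{corollary}[The Recovery Conjecture]\label{cor:pds}
Under the same hypothesis and for the same $k$, let $0<q<p<1$ satisfy $q\le1/2$ and $k^2(p-q)^2/(nq)\le n^{-\epsilon}$. Then no polynomial time algorithm locates $S$ in $\mathcal G(n,k,p,q)$.
\end{corollary}

\begin{theorem}[The Log-Density Barrier]\label{thm:dvr}
Assume part (ii) of Conjecture \ref{conj} for some $r\ge4$ and some $\sigma>0$. Let $k=\lfloor n^\beta\rfloor$, $p=n^{-\alpha_1}$ and $q=n^{-\alpha_0}$, where
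$$0<\beta<1/2\qquad\text{and}\qquad0<\beta\alpha_0<\alpha_1<\alpha_0 .$$
Then no polynomial time test between $\mathcal G(n,q)$ and $\mathcal G(n,k,p,q)$ has advantage.
\end{theorem}

The boundary $\alpha_1=\beta\alpha_0$ is the one attained by efficient tests \cite{BCCFV10,DMW25}. The next corollary matches the $n^{1/4+\epsilon}$ approximation of \cite{BCCFV10}.

\begin{corollary}[Densest $k$-Subgraph]\label{cor:dks}
Under the hypothesis of Theorem \ref{thm:dvr}, no polynomial time algorithm approximates densest $k$-subgraph within $n^{1/4-\epsilon}$, for any $\epsilon>0$. This holds even on the planted dense subgraph model.
\end{corollary}

\section{Growing Lists of Guesses}\label{sec:lists}

A \emph{guess} is a pair $g=(w,t)$ of a variable and a field element. It is \emph{right} if $t=y_w$. A \emph{list on} $W$ is a subset $X\subseteq W\times\bF$, and it is \emph{simple} if it has at most one guess for each variable. Let $R(X)$ be the number of right guesses in $X$. Put $x_g=1$ if $g$ is right and $x_g=-1/(F-1)$ otherwise. The \emph{weight} of $X$ is
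$$x(X)=\sum_{g\in X}x_g=R(X)-\frac{|X|-R(X)}{F-1}.$$
The full list $W\times\bF$ has weight zero, so taking the complement of a list negates its weight.

Fix a constant integer $J$, and reserve the following disjoint sets of variables:
\begin{itemize}
\item one variable $z_*$, and sets $Z_1,\dots,Z_{r-2}$ of size $\ell$;
\item for each $X\in\{U,B,C\}$, a set $W^X_0$ of size $\ell$ and sets $W_1^X,\dots,W_J^X$ of size $\lfloor K/4J\rfloor$.
\end{itemize}
The \emph{seeds} are $z_*$ and the variables in the sets of size $\ell$. There are $(r+1)\ell+1$ of them.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textbf{Algorithm} \pr{Grow}

\emph{Input}: the equations, and one guess for each seed. For each $X\in\{U,B,C\}$:
\begin{enumerate}
\item Let $X_0$ be the list of guesses for $W_0^X$.
\item For $i=0,\dots,J-1$, take each equation on a tuple $(w',w,\dots)$ in $W^X_{i+1}\times W^X_i\times Z_1\times\dots\times Z_{r-2}$. For each guess $(w,t)\in X_i$, substitute it and the seed guesses, and solve for $y_{w'}$. Let $X_{i+1}$ be the set of guesses obtained.
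\end{enumerate}
\end{minipage}}
\medskip

\subsection{Sizes of the Lists}

Each step multiplies the size of a list by about $b$, and its number of right guesses by about $a$.

\begin{lemma}[List Growth]\label{lem:grow}
Suppose that $a\to\infty$, that $H_1$ holds and that the seed guesses are right. There is a constant $c=c(J)>0$ such that, with probability $1-o(1)$, for all $X$ and all $i\le J$,
$$|X_i|\le\ell(b\log n)^i,\qquad R(X_i)\ge c\min(K,\ell a^i),$$
and $X_i$ is simple whenever $\ell(b\log n)^i\le K^{1/3}$.
\end{lemma}

\begin{proof}
The claims hold for $i=0$. Different steps use different tuples, so we may condition on $y$ and $X_i$ and treat the equations of the next step as fresh. We have
$$\bE|X_{i+1}|\le K\mu\ell^{r-2}|X_i|=b|X_i|,$$
and Markov's inequality gives the size bound.

A variable $w'$ receives its true value if some clean equation joins it to a variable with a right guess in $X_i$. These events are independent over $w'$. Each has probability
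$$1-e^{-aR(X_i)/K}\ge\tfrac12\min(1,aR(X_i)/K).$$
The expected number that occur is at least $\min(K,aR(X_i))/10J$, which tends to infinity. By Chebyshev's inequality, at least half this many occur with probability $1-o(1)$. Induction gives the second bound with $c=(20J)^{-J}$.

Finally, suppose that $X_i$ is simple and $b|X_i|\le K^{1/3}$. Then $X_{i+1}$ is simple unless two of the equations that produce guesses have the same first variable. This has probability at most $K(b|X_i|/K)^2\le K^{-1/3}$.
\end{proof}

\subsection{Counting Satisfied Equations}

Assign each equation independently and uniformly to one of $T=\lceil\log^2n\rceil$ batches. Let $U$ and $C$ be simple lists on $W_L^U$ and $W_i^C$, and let $B$ be any list on $W_s^B$. We require these lists to be determined by the output of \pr{Grow}.

Fix a batch. For distinct guesses $u,v\in U$, with variables $w_u$ and $w_v$, consider the equations of this batch on tuples in
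$$\{w_u\}\times\{w_v\}\times W_s^B\times W_i^C\times Z_1\times\dots\times Z_{r-4}.$$
Let $N_{uv}$ count those that are satisfied by $u$, $v$, some guess in $B$, some guess in $C$ and the seed guesses. Define $N_{uu}$ in the same way, with the seed $z_*$ in the second position.

\begin{lemma}[Substitution]\label{lem:sub}
Given $y$ and the lists, the counts $N_{uv}$ are independent Poisson variables, and counts from different batches are independent. Put
\begin{equation}\label{eq:rates}
q_0=\frac{b\,|B|\,|C|}{TKF\ell^2},\qquad p_0=\left(1-\frac1F\right)\frac{a\,x(B)\,x(C)}{TK\ell^2}.
\end{equation}
Under $H_0$, every mean is $q_0$, whatever the seed guesses are. Under $H_1$ with right seed guesses, $\bE N_{uv}=q_0+p_0x_ux_v$ for $u\ne v$, and $\bE N_{uu}=q_0+p_0x_u$.
\end{lemma}

\begin{proof}
The tuples used by \pr{Grow} have their third variable in $Z_1$, so they are not used here. Different pairs $(u,v)$ use different tuples. Poisson thinning now gives the independence and the Poisson laws.

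Since $C$ is simple and the third coefficient is nonzero, an equation is satisfied by at most one pair of guesses in $B\times C$. We can therefore compute the mean by summing over these pairs.

Suppose that exactly $j$ of the $r$ substituted guesses are wrong. A clean equation is satisfied when a sum of $j$ independent uniform nonzero elements vanishes. The probability $\phi_j$ of this event obeys $\phi_0=1$ and $\phi_{j+1}=(1-\phi_j)/(F-1)$. Hence
$$\phi_j=\frac1F+\left(1-\frac1F\right)\left(\frac{-1}{F-1}\right)^j.$$
An equation with a uniform right side is satisfied with probability $1/F$. So under $H_1$ an equation is satisfied with probability $1/F+\pi(1-1/F)\prod_gx_g$, where $g$ ranges over the substituted guesses. Under $H_0$ the second term is absent. Sum over $B\times C$ and multiply by $\mu\ell^{r-4}/T=b/(TK\ell^2)$.
\end{proof}

\section{Multiscale Poisson Kernels}\label{sec:kernel}

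Let $\Lambda=\log^4n$, fix $\epsilon>0$, and let $n^{-2}\le\chi\le\Lambda^{-2}$. A \emph{scale} is a signed power of two $\theta$ with $n^{-3}\le\theta\le2n^3$ or $n^{-3}\le-\theta\le2n^{-\epsilon}$. There are $O(\log n)$ scales. For each of them put
\begin{equation}\label{eq:scales}
p_\theta=\frac{\Lambda\chi}{\theta},\qquad q_\theta=\frac{\chi}{\theta^2},\qquad g_\theta=(f-1)\,\mathbf 1\left\{\frac12<\frac{f-1}{\theta}\le1\right\}.
\end{equation}
For negative $\theta$ we have $\Lambda|\theta|<1$, so $q_\theta+p_\theta>0$ at every scale.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textbf{Algorithm} \pr{Poisson-Kernel}

\emph{Input}: a count $N_\theta$ for each scale.
\begin{enumerate}
\item Draw $Y_1,\dots,Y_M$ independently from $\mQ$, where $M=n^{17}$. Let $\bar g_\theta=M^{-1}\sum_jg_\theta(Y_j)$.
\item Form the following weights, which sum to one:
$$\omega_j=\frac1M\left[1+\sum_\theta\frac{N_\theta-q_\theta}{p_\theta}\big(g_\theta(Y_j)-\bar g_\theta\big)\right].$$
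\item If some weight is negative, output $Y_1$. Otherwise output $Y_j$ with probability $\omega_j$.
\end{enumerate}
\end{minipage}}

\begin{lemma}[Multiscale Kernel]\label{lem:kernel}
Suppose that $\chi^2(\mP\|\mQ)\le\chi$ and $\mQ(f<1-n^{-\epsilon})=o(n^{-2})$. Let $N_\theta\sim\Poi(q_\theta+\xi p_\theta)$ with $\xi\in\{0,1\}$. In total variation, the output is within $o(n^{-2})$ of $\mQ$ if $\xi=0$, and within $o(n^{-2})$ of $\mP$ if $\xi=1$.
\end{lemma}

\begin{proof}
We first show that the weights are rarely negative. Since $|g_\theta|\le2g_\theta^2/|\theta|$, we have $\bE_\mQ|g_\theta|\le2\chi/|\theta|$. By Hoeffding's inequality, $|\bar g_\theta|\le3\chi/|\theta|$ except with probability
$$2\exp(-2M\chi^2/\theta^4)=n^{-\omega(1)}.$$
If $\Lambda|\theta|\le1$ then $|p_\theta|\le q_\theta$, and otherwise $|p_\theta|\le\Lambda^2\chi\le1$. Thus $\bE N_\theta\le2q_\theta+1$. Markov's inequality for $e^{N_\theta}$ gives $N_\theta\le4q_\theta+\log^2n$, except with probability $n^{-\omega(1)}$.

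Suppose that these bounds hold. The numbers $g_\theta(Y_j)$ and $\bar g_\theta$ have the sign of $p_\theta$ and absolute value at most $|\theta|$. So the term of scale $\theta$ in $M\omega_j$ equals
$$\frac{N_\theta-q_\theta}{|p_\theta|}\big(|g_\theta(Y_j)|-|\bar g_\theta|\big)\ge-\frac{q_\theta|\theta|+N_\theta|\bar g_\theta|}{|p_\theta|}\ge-\frac{5+3\log^2n}{\Lambda}.$$
There are $O(\log n)$ scales, so every weight is positive.

The second moment of $\sum_j|\omega_j|$ is polynomially bounded. By Cauchy--Schwarz, the law of the output is therefore within $n^{-\omega(1)}$ of the signed measure $\bE\sum_j\omega_j\delta_{Y_j}$. Let $g=\sum_\theta g_\theta$. Since $(N_\theta-q_\theta)/p_\theta$ has mean $\xi$ and is independent of the $Y_j$, this measure has density
$$1+\xi(1-1/M)(g-\bE_\mQ g)$$
with respect to $\mQ$. For $\xi=0$ it is $\mQ$.

For $\xi=1$, note that $g$ equals either $f-1$ or $0$ at each point. It equals $f-1$ unless $|f-1|\le n^{-3}$, or $f-1>n^3$, or $f<1-n^{-\epsilon}$. Hence
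$$\bE_\mQ|f-1-g|\le n^{-3}+\chi n^{-3}+\mQ(f<1-n^{-\epsilon})=o(n^{-2}).$$
This also bounds $|\bE_\mQ g|$, and $\bE_\mQ|g|\le2$. So the density is within $o(n^{-2})$ of $f$ in $L^1(\mQ)$.
\end{proof}

\section{Average-Case Reduction to Poisson Submatrix Problems}\label{sec:red}

Let $\Poi_S(p,q)$ be the law of an $n\times n$ array of independent Poisson entries, with mean $q+p$ on $S\times S$ and $q$ elsewhere. Here $p$ may be negative.

The reduction takes a level $L$ and at most $T$ \emph{requests}. A request consists of rates $(p,q)$, a choice of $C$ among the lists $C_i$, and a choice of $B$ among the lists $B_s$ and their complements in $W_s^B\times\bF$.

The reduction also takes \emph{advice}, which we will later enumerate. The advice consists of a guess for each seed, claimed values of all $R(B_i)$ and $R(C_i)$, and an integer $n'\le n$. Since $F$ and $K$ are polynomial in $n$, there are $n^{O(\ell)}$ advice strings.

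\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textbf{Algorithm} \pr{Equations-to-Submatrix}
\begin{enumerate}
\item Run \pr{Grow}. Abort unless $U_L$ is simple and $|U_L|\ge n'$. Let $U$ consist of its first $n'$ guesses, ordered by variable. Map $U$ into $[n]$ by a uniform injection.
\item For each request, compute $p_0$ and $q_0$ from \eqref{eq:rates} and the claimed values. Abort unless $C$ is simple, $0<p/p_0\le1$ and $q_0\le q$.
\item For each request, form the counts $N_{uv}$ from a batch of its own. Keep each counted equation with probability $p/p_0$, and add $\Poi(q-q_0p/p_0)$ to each count. Place the results in an $n\times n$ array using the injection. Fill the other entries with $\Poi(q)$ samples. All of these choices are independent.
\end{enumerate}
\end{minipage}}

\begin{theorem}[Reduction to Poisson Arrays]\label{thm:red}
Suppose that $F\ge n^{10}$ and that every request has $|p|\le n^4$.
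\begin{enumerate}
\item Under $H_0$, for any advice and conditionally on not aborting, the arrays are independent and have i.i.d.\ $\Poi(q)$ entries.
\item Under $H_1$, suppose that with right seed guesses the following hold with probability $1-o(1)$:
\begin{itemize}
\item $U_L$ is simple, $|U_L|\le n$ and $R(U_L)\ge k$;
\item the conditions of Step 2 hold for the true values of $R(B_i)$ and $R(C_i)$.
\end{itemize}
Then there is a choice of advice, depending only on $y$ and the equations used by \pr{Grow}, and a random set $S$, with the following property. Up to total variation $o(1)$, the set $S$ is a uniform $k$-subset of $[n]$, and given $S$ the arrays are independent with laws $\Poi_S(p,q)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Aborting depends only on the lists and the advice. Part 1 follows from Lemma \ref{lem:sub} and Poisson thinning.

For part 2, take the right seed guesses and the true values. Take $n'$ so that $U$ has exactly $k$ right guesses, and let $S$ be their image in $[n]$. Condition on $y$ and the lists. Then $S$ is uniform. Given the injection, Lemma \ref{lem:sub} shows that the entries are independent and Poisson. Those on the image of $U$ have mean $q+px_ux_v$, or $q+px_u$ on the diagonal, and the others have mean $q$.

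Each mean differs from that in $\Poi_S(p,q)$ by at most $|p|/(F-1)$. The total variation distance between two Poisson laws is at most the difference of their means. The total error is thus at most $Tn^6/(F-1)=o(1)$.
\end{proof}

\section{Computational Barriers}\label{sec:bar}

In each proof we choose $K,F,a$ and $b$. These determine $\pi$ and $m$ through \eqref{eq:ab}.

\subsection{The Recovery Barrier}

We prove Theorem \ref{thm:rec}. Decreasing $\epsilon$ if necessary, assume that $\epsilon\le1-\beta$. Let $\gamma=\epsilon/100$, take an integer $J\ge\max(100/\gamma,2/\sigma)$, and set
$$a=n^\gamma,\qquad b=a^{2+1/(4J)},\qquad\ell=\lceil n^{2\beta-1+\epsilon/2}\rceil,\qquad K=\ell F,$$
where $F$ is a prime in $[a^J,2a^J]$. Then $F\ge n^{100}$ and $\pi\ge a^{-2}\ge K^{-\sigma}$. Also
$$m\pi^2\le K^r\mu\pi^2=KF^{r-2}\,\frac{a^2}{b}=KF^{r-2}a^{-1/(4J)},$$
so the instance falls under part (i) of Conjecture \ref{conj}. We record that
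\begin{equation}\label{eq:kl}
\ell\le n,\qquad k^2/\ell\le n^{1-\epsilon/2},\qquad k/\ell\ge n^{\epsilon/2}/4 .
\end{equation}

\begin{lemma}[Available Rates]\label{lem:avail}
Call $(p,q)$ \emph{admissible} if $n^{-4}\le|p|\ell\le n^4$ and $q\ge a^{10}p^2\ell$, and if also $|p|\ell\ge1$ when $p<0$. For any $T$ or fewer admissible pairs, one can choose $L$ and the lists so that both hypotheses in part 2 of Theorem \ref{thm:red} hold.
\end{lemma}

\begin{proof}
Work on the event of Lemma \ref{lem:grow}. For $i\le J-1$ it gives
$$|X_i|\le\ell a^{2i+1/2},\qquad R(X_i)\ge c\ell a^i,\qquad x(X_i)\ge c\ell a^i/2.$$
The last bound holds because $|X_i|/(F-1)\le2\ell a^{i-1/2}$. Moreover, $X_i$ is simple whenever $a^i\le n^5$, since then $\ell a^{2i+1/2}\le n^{12}\le K^{1/3}$.

Let $L$ be least with $\ell a^L\ge ak$. Then $a^L\le a^2k/\ell$, so $U_L$ is simple. We have $R(U_L)\ge cak\ge k$, and $|U_L|\le a^5k^2/\ell\le n$ by \eqref{eq:kl}.

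Given an admissible pair, let $d$ be the least integer with $a^d\ge a|p|\ell$. Then $a^d\le a^2|p|\ell$ and $|d|\gamma\le5$. Choose the lists as follows.
\begin{itemize}
\item If $d\le0$, which forces $p>0$, take $B=B_{J-1+d}$ and $C=C_0$.
\item If $d\ge1$ and $p>0$, take $B=B_{J-1}$ and $C=C_d$.
\item If $d\ge1$ and $p<0$, take $B$ to be the complement of $B_{J-1}$, and $C=C_d$.
\end{itemize}
The complement has size at most $KF\le4\ell a^{2J}$. So in all three cases $C$ is simple, $x(B)x(C)$ has the sign of $p$, and
$$|B||C|\le\ell^2a^{2J+2d+1},\qquad|x(B)x(C)|\ge c^2\ell^2a^{J-1+d}/4.$$
Substituting in \eqref{eq:rates} and using $b\le a^3$, we obtain
$$q_0\le\frac{a^{2d+4}}{\ell}\le a^8p^2\ell\le q,\qquad|p_0|\ge\frac{c^2a^d}{16T\ell}\ge\frac{c^2a}{16T}|p|\ge|p|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
Suppose that a polynomial time algorithm $\mathcal A$ locates $S$ with constant $\eta$. Put $\chi=n^{-\epsilon/4}/\ell$. By hypothesis, $\chi^2(\mP\|\mQ)\le\chi$.

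The pairs $(p_\theta,q_\theta)$ of \eqref{eq:scales} are admissible. Indeed, $|p_\theta|\ell=\Lambda n^{-\epsilon/4}/|\theta|$ lies in $[n^{-4},n^4]$, and it is at least $1$ for negative $\theta$. Also
$$p_\theta^2\ell/q_\theta=\Lambda^2n^{-\epsilon/4}\le a^{-10}.$$
We request all of these pairs, and one further admissible pair $(p_*,q_*)=(1/\ell,a^{10}/\ell)$. Let $\nu=k^2q_*$ and $\Delta=\eta^2k^2p_*$.

For each advice string, our test does the following.
\begin{enumerate}
\item Run \pr{Equations-to-Submatrix}. If it aborts, move to the next string.
\item Apply \pr{Poisson-Kernel} entry by entry to the arrays indexed by the scales. Run $\mathcal A$ on the resulting matrix to obtain a $k$-set $\hat S$.
\item Accept the string if the array with rates $(p_*,q_*)$ has sum at least $\nu+\Delta/2$ on $\hat S\times\hat S$.
\end{enumerate}
The test outputs $H_1$ if any string is accepted. It runs in time $n^{O(\ell)}=K^{O(\ell)}$.

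Under $H_0$, the last array is independent of $\hat S$, so the sum in Step 3 is $\Poi(\nu)$. Since $\Delta\le\nu$, a Chernoff bound shows that a given string is accepted with probability at most $\exp(-\Delta^2/16\nu)$. By \eqref{eq:kl},
$$\frac{\Delta^2}{\nu}=\frac{\eta^4k^2}{a^{10}\ell}\ge\ell\,n^{\epsilon/2}.$$
A union bound over the $n^{O(\ell)}$ strings shows that the Type I error is $o(1)$.

Under $H_1$, consider the advice given by Theorem \ref{thm:red}. By Lemmas \ref{lem:avail} and \ref{lem:kernel}, up to total variation $o(1)$, the input of $\mathcal A$ is an instance of submatrix recovery with planted set $S$. Given $S$, the last array is independent of that input and has law $\Poi_S(p_*,q_*)$. With probability at least $\eta$ we have $|\hat S\cap S|\ge\eta k$. The sum in Step 3 is then Poisson with mean at least $\nu+\Delta$, and it exceeds the threshold with probability $1-o(1)$.

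The Type I$+$II error is therefore at most $1-\eta+o(1)$, which contradicts Conjecture \ref{conj}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pds}]
We have $\chi^2(\mP\|\mQ)\le2(p-q)^2/q$ and $f\ge1-2(p-q)$. The hypothesis gives $p-q=O(n^{-\epsilon/2})$. Apply Theorem \ref{thm:rec} with $\epsilon/3$, and read the graph from the entries above the diagonal.
\end{proof}

For $\mP=\mathcal N(\rho,1)$ and $\mQ=\mathcal N(0,1)$, we have $\chi^2=e^{\rho^2}-1$, and $f\ge1-2\rho\log n$ except with $\mQ$-probability $n^{-\omega(1)}$. So Theorem \ref{thm:rec} also applies whenever $0<\rho\le n^{1/2-\epsilon}/k$.

\subsection{The Log-Density Barrier}

\begin{proof}[Proof of Theorem \ref{thm:dvr}]
Choose $\beta_1\in(\beta,1/2)$ with $\beta_1\alpha_0<\alpha_1$, and let $\kappa=\alpha_0+10/\beta$. Next choose $\beta_2\in(\beta_1,1/2)$ so close to $\beta_1$ that $\delta=(\beta_2-\beta_1)\kappa$ satisfies
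$$\delta<\alpha_0/2\qquad\text{and}\qquad\beta_1\alpha_0+\delta<\alpha_1 .$$
Finally take $J$ large, put $\gamma=\kappa/J$, and set
$$b=n^\gamma,\qquad a=b^{\beta_1},\qquad K=\lceil n^{\beta_2\kappa}\rceil,$$
with $F$ a prime in $[n^{(1-\beta_2)\kappa},2n^{(1-\beta_2)\kappa}]$. Then $F\ge K\ge n^{10}$, $\ell=1$ and $KF=\Theta(b^J)$. For large $J$ we have $\pi\ge1/b\ge K^{-\sigma}$. Moreover,
$$\log_K\frac{m\pi}{K^{r-1}}\to\frac{\beta_1}{\beta_2J}<\frac1J,\qquad\log_F\frac1\pi\to\frac{1-\beta_1}{(1-\beta_2)J}>\frac1J .$$
So the instance falls under part (ii) of Conjecture \ref{conj}.

We check the hypotheses of Theorem \ref{thm:red} on the event of Lemma \ref{lem:grow}. For large $J$ there is an integer $L$ with $\beta/\beta_1<L\gamma<1$. The list $U_L$ is simple and has at most $n^{L\gamma+o(1)}\le n$ guesses. At least $cn^{\beta_1L\gamma}\ge k$ of them are right.

Let $d$ be the least integer with $d\gamma>\alpha_0$. Take $C=C_0$ and $B=B_s$, where $s=J-d-1$. Then $R(B)\ge ca^s$ and $|B|\le b^sn^{o(1)}$. Since $(1-\beta_1)d\gamma>\delta$, the ratio $(b/a)^s/F$ is polynomially small, and so $x(B)\ge ca^s/2$. Now \eqref{eq:rates} gives
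$$q_0\le n^{-d\gamma+o(1)},\qquad p_0\ge n^{-\beta_1d\gamma-\delta-o(1)} .$$
Since $\alpha_0<d\gamma\le\alpha_0+\gamma$, for large $J$ we get $q_0\le q$ and $p_0\ge2p$.

We make $T$ identical requests with these lists and with rates
$$q'=-\log(1-q)\ge q,\qquad p'=\log\frac{1-q}{1-p}\in(0,2p].$$
Turn each array into a graph by placing an edge at each nonzero entry above the diagonal. Relabel each graph by its own uniform permutation. Under $H_0$, for any advice that does not abort, we obtain $T$ independent samples of $\mathcal G(n,q)$. Under $H_1$, for the advice of Theorem \ref{thm:red}, we obtain $T$ independent samples of $\mathcal G(n,k,p,q)$, up to total variation $o(1)$.

Suppose that a polynomial time test $\mathcal A$ has Type I$+$II error at most $1-\eta$ for large $n$. For each advice string that does not abort, run $\mathcal A$ on the $T$ graphs and on $T$ fresh samples of $\mathcal G(n,q)$. Accept the string if the first acceptance frequency exceeds the second by $\eta/2$. On independent samples, Hoeffding's inequality bounds the error of this comparison by $e^{-\Omega(T)}=n^{-\omega(1)}$. There are only $n^{O(1)}$ advice strings. So the test that outputs $H_1$ when some string is accepted runs in polynomial time and has error $o(1)$. This contradicts Conjecture \ref{conj}.
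\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dks}]
Assume that $\epsilon<1/4$, and take $\beta=1/2-\epsilon/2$, $\alpha_0=1/2$ and $\alpha_1=1/4$. With high probability the planted set spans at least $k^2p/4$ edges. In $\mathcal G(n,q)$, some $k$-set spans $k\log n$ edges with probability at most $n^k(ekq)^{k\log n}=o(1)$. The ratio $kp/(4\log n)$ exceeds $n^{1/4-\epsilon}$. So an approximation algorithm would give a test contradicting Theorem \ref{thm:dvr}.
\end{proof}

\section{Evidence for the \pr{lin} Conjecture}\label{sec:ev}

Say that a statistic has \emph{degree $D$} if it is a sum of functions, each of which depends on at most $D$ right sides. The functions may depend arbitrarily on all the left sides. We rule out degrees that exceed $\ell$ by a polynomial factor. As in \cite{DMW25}, we discard a rare event in part (ii).

\begin{proposition}[Low-Degree Lower Bound]\label{prop:ld}
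Under condition (i) or (ii) of Conjecture \ref{conj}, there are a constant $\delta>0$ and an event $\mathcal E$ with $\bP_{H_1}(\mathcal E)=1-o(1)$ such that every statistic $\psi$ of degree $D=\ell K^\delta$ satisfies
$$\big|\bE_{H_1}[\psi\mathbf 1_{\mathcal E}]-\bE_{H_0}\psi\big|\le o(1)\sqrt{\bE_{H_0}\psi^2}.$$
\end{proposition}

\begin{proof}
Let $A$ be the matrix of left sides and $h$ the vector of right sides. The expected number of sets of $j$ equations that cover exactly $v$ variables is at most
\begin{equation}\label{eq:count}
\frac{K^v}{v!}\cdot\frac{(\mu v^r)^j}{j!}.
\end{equation}

In case (i), let $\mathcal E$ be the sure event. In case (ii), define $\tau$ by $\pi F=F^\tau$. The hypothesis then gives $\mu\pi K^\tau=O(K^{-\epsilon})$. Let $\mathcal E$ be the event that every set of $j\le D$ clean equations covers at least $\tau j$ variables. By \eqref{eq:count} with $\mu\pi$ in place of $\mu$, for small $\delta$,
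$$\bP_{H_1}(\mathcal E^c)\le\sum_{1\le j\le D}rj\,\big(\mu\pi K^\tau(rD)^r\big)^j=o(1).$$

Expand $\psi$ in the characters $e_t(h)=\exp(2\pi\mathrm i\,t^\top h/F)$, where $t$ has at most $D$ nonzero entries. In this formula alone, $\pi$ is the circle constant. Given $A$, the characters are orthonormal under $H_0$. Averaging over the secret and the noise gives
$$\bE_{H_1}[e_t\mathbf 1_{\mathcal E}\mid A]=\mathbf 1\{t^\top A=0\}\,\bP(\mathcal E\text{ holds and the support of }t\text{ is clean}\mid A).$$
The character $t=0$ contributes at most $\sqrt{\bP_{H_1}(\mathcal E^c)\,\bE_{H_0}\psi^2}$ to the difference. By Cauchy--Schwarz, it remains to show that the expected sum $\Sigma$ of the squares of these coefficients, over $t\ne0$, is $o(1)$.

Suppose that the support of $t$ consists of $j$ equations covering $v$ variables. The coefficient is at most $\pi^j$, and in case (ii) it vanishes unless $v\ge\tau j$. Over the random $c_i$, the event $t^\top A=0$ has probability at most $(F-1)^{-v}$. It is impossible if some variable occurs only once, so we may assume that $v\le rj/2$. There are at most $F^j$ vectors $t$ on each support. Hence \eqref{eq:count} gives
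$$\Sigma\le\sum_{1\le j\le D}\sum_v\frac{(\mu\pi^2F)^j}{j!}\cdot\frac{(2K/F)^v}{v!}\,v^{rj}.$$

In case (i), use $v\le rj/2$ and $K/F\le\ell\le D$ to get
$$\frac{(2K/F)^v}{v!}\,v^{rj}\le(6\ell)^vv^{rj-v}\le O(1)^j(Dj)^{rj/2}.$$
Each term of $\Sigma$ is then at most $\big(O(1)\mu\pi^2FD^{r-1}\big)^j\le\big(O(1)K^{(r-1)\delta-\epsilon}\big)^j$.

In case (ii), use $K\le F$ and $v\ge\tau j$. Each term is at most
$$\big(\mu\pi F^\tau(K/F)^\tau(2rD)^r\big)^j\le\big(O(1)K^{r\delta-\epsilon}\big)^j.$$
There are at most $rj$ values of $v$ for each $j$. So $\Sigma=o(1)$ in both cases when $\delta$ is small.
\end{proof}

\section{Further Questions}\label{sec:open}

\begin{itemize}
\item \textbf{Planted clique as the source.} The questions in \cite{BBH19} ask above all for reductions from planted clique. For sparse recovery and for the log-density regime, these remain open. Our recovery reduction takes subexponential time, which is enough to solve planted clique outright.
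\item \textbf{Constant noise.} The lists grow only when $a>1$, and they stay below the threshold only when $a^2<b$. For constant $\pi$, this window has constant width. Can either theorem be based on constant-noise equations with polynomial slack in $m$?
\item \textbf{Depleted submatrices.} The lower tail condition in Theorem \ref{thm:rec} excludes pairs such as $\mP=\mathrm{Bern}(q/2)$ and $\mQ=\mathrm{Bern}(q)$. Complements of lists give negative signals of only polynomially small relative size. Is there a reduction to recovering a planted independent set in a sparse graph?
\end{itemize}

\end{document}
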